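\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\underline{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\title{\Large\textbf{The optimal strong rate for the stochastic heat equation\\ with a distributional reaction term}}
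\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the tamed Euler finite-difference scheme for the stochastic heat equation on the torus, with space-time white noise and a reaction term $b$ in the Besov space $\C^\alpha$, $\alpha<0$. For every $\alpha>-3/2$, we prove that the scheme converges in $L^m(\Omega)$ with rate exactly $1/2$ in space and $1/4$ in time. The rate known so far decreased with $\alpha$, was not explicit when $b$ is a measure, and was unavailable for $\alpha<-1$. We show that the new rate is optimal for each such $b$, and that the estimate fails when $\alpha<-3/2$. We also obtain strong existence and pathwise uniqueness for all $\alpha>-3/2$.

The proof uses the averaging effect of the noise in space as well as in time, and a cancellation in the second-order expansion of the reaction term.
\end{abstract}

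\noindent\textit{\textbf{Keywords and phrases:} Numerical approximation of SPDEs, regularisation by noise, pathwise uniqueness.}

\medskip
\noindent\textbf{MSC2020 subject classification:} 65C30, 60H50, 60H15, 60H35.

\section{Introduction}

Gy\"ongy \cite{Gy} proved that finite-difference approximations of stochastic reaction-diffusion equations with a Lipschitz drift converge strongly, with rate $1/2$ in space and $1/4$ in time. Davie and Gaines \cite{DG} showed that these rates are sharp. Butkovsky, Dareiotis and Gerencs\'er \cite{BDG} recovered them, up to an arbitrarily small loss, for bounded measurable drifts. For smooth drifts, higher rates can be reached by weakening the norm \cite{GS} or by sampling other functionals of the noise \cite{DGK,AGK}.

This paper is concerned with the equation
\begin{equation}\label{eq:spde}
\partial_t u_t(x)=\Delta u_t(x)+b(u_t(x))+\xi,\qquad u_0=\psi_0,\qquad (t,x)\in(0,1]\times\T,
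\end{equation}
where $\T=\R/\mathbb Z$, $\xi$ is a space-time white noise and $b$ is a distribution in $\C^\alpha=\mathcal B^\alpha_{\infty,\infty}(\R)$. The Dirac mass, which gives the skew equation of \cite{BZ}, belongs to $\C^{-1}$. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} proved strong well-posedness for $b\in\mathcal B^\gamma_{p,\infty}\subset\C^\alpha$ when $\alpha=\gamma-1/p\ge-1$ and $\gamma>-1$, and weak existence when $\alpha>-3/2$. Butkovsky and Mytnik \cite{BM} proved weak uniqueness for $\alpha>-3/2$. To our knowledge, pathwise uniqueness has remained open for $\alpha\in(-3/2,-1)$.

The closest work to ours is that of Gouden\`ege, Haress and Richard \cite{GHR}. They study the explicit finite-difference scheme with space step $(2n)^{-1}$, time step of order $n^{-2}$ and a mollified drift. For $\alpha\in(-1,0)$, they bound the strong error by $n^{-\frac{1}{2(1-\alpha)}+\eps}$. In the limit case $\alpha=-1$, $p<\infty$, they obtain a positive exponent which is not explicit and is smaller than $1/4$ (see \cite[Theorem 2.7 and Corollary 2.9]{GHR}). We know of no later improvement.

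\smallskip
We show that the singularity of $b$ has no effect on the rate. Let $u^n$ be the same scheme, with $b$ mollified by a Gaussian kernel of variance $1/n$, and let $\psi_0$ be $\frac12$-H\"older. For all $\alpha>-3/2$, all $m\ge2$ and large $n$,
\[
C^{-1}n^{-\frac12}\le\sup_{t\in[0,1],\,x\in\T}\|u_t(x)-u^n_t(x)\|_{L^m(\Omega)}\le C\,n^{-\frac12},
\]
see Theorems \ref{thm:main} and \ref{thm:opt}. The absence of a loss $n^{\eps}$ appears to be new even for bounded measurable $b$. For $\alpha<-3/2$, the upper bound cannot hold uniformly on balls of $\C^\alpha$. The estimate behind the upper bound also gives strong well-posedness for all $\alpha>-3/2$ (Theorem \ref{thm:wp}). We do not settle the endpoint $\alpha=-3/2$.

\smallskip
Let us describe the two mechanisms involved. Consider a component of $b$ with frequency $\omega$ and amplitude $\omega^{-\alpha}$. The scheme resolves the frequencies $\omega\lesssim\sqrt n$.

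First, this component contributes a fluctuation to the solution. Averaging in time alone bounds it by $\omega^{-\alpha-2}$. Since one derivative is lost when two solutions are compared, this leads to the condition $\alpha>-1$. We write the fluctuation as an integral against $\xi$ and use the orthogonality of the noise in space too, which gives $\omega^{-\alpha-3}$.

Secondly, the component interacts with itself and creates an effective drift. Power counting gives it the size $\omega^{-2\alpha-3}$. However, the leading term has the form $\EE[b'(Z_1)b(Z_2)]$ for a Gaussian pair that is almost exchangeable. It is therefore close to a derivative of $\frac12\EE[b(Z_1)b(Z_2)]$ in a slow variable, and the true size is $\omega^{-2\alpha-4}$. At $\omega=\sqrt n$, this is at most $n^{-1/2}$ exactly when $\alpha\ge-3/2$.

Our dyadic martingale decomposition is the one underlying L\^e's stochastic sewing lemma \cite{Le}, in the shifted form of \cite{Ge,MP}. The a priori bound of Proposition \ref{prop:apriori} is, for the continuous equation, of the type proved in \cite{ABLM}. Applying It\^o's formula to the forecast of a Volterra process is a known device, see e.g.\ \cite{VZ}. The kernel comparisons are in the spirit of \cite{BDG}.

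\paragraph{Organisation of the paper.}
Section \ref{sec:frame} contains the setting, the main results and the proof of their optimality. In Section \ref{sec:conv}, the main results are reduced to an a priori bound and two estimates on differences. The first two of these three statements are proved in Section \ref{sec:first}, and the last one, which contains the cancellation, in Section \ref{sec:second}. Estimates on the linear equation are collected in Appendix \ref{app}.

\section{Framework and results}\label{sec:frame}

\subsection{Notations and definitions}

\begin{itemize}[leftmargin=*,itemsep=1pt]
\item The filtration $(\F_t)$ satisfies the usual conditions and $\xi$ is an $(\F_t)$-white noise. We write $\EE^s=\EE[\,\cdot\,|\F_s]$, $\|Y\|_q$ for the $L^q(\Omega)$ norm and $\|Y\|_{q|s}=(\EE^s|Y|^q)^{1/q}$. Random variables depending on parameters are taken in jointly measurable versions. An exponent $m\in[2,\infty)$ is fixed.
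\item $p_t(x-y)$ is the kernel of $P_t=e^{t\Delta}$ on $\T$, and $|x-y|$ is the distance on $\T$. We set $O_t(x)=\int_0^t\!\int_\T p_{t-r}(x-y)\,\xi(\mathrm dr,\mathrm dy)$.
\item $G_v$ is the convolution on $\R$ with the centred Gaussian density of variance $v$. For $\alpha<0$, we use the equivalent norm $\|g\|_{\C^\alpha}=\sup_{0<v\le1}v^{-\alpha/2}\|G_vg\|_\infty$. Then $G_v$ is a contraction of $\C^\alpha$ and, for $v>0$ in a bounded set and $j\ge0$,
\begin{equation}\label{eq:heat}
\|(G_vg)^{(j)}\|_\infty\le C\|g\|_{\C^\alpha}v^{\frac{\alpha-j}2},\qquad \|G_vg-g\|_{\C^{\alpha-1}}\le C\|g\|_{\C^\alpha}v^{\frac12}.
\end{equation}
A sequence converges in $\C^{\alpha-}$ if it is bounded in $\C^\alpha$ and converges in $\C^{\alpha'}$ for all $\alpha'<\alpha$. The space of smooth functions that are bounded with all their derivatives is $\C_b^\infty$.
\item An initial condition is an $\F_0$-measurable random field $\psi$ on $\T$ with $[\psi]_0:=\sup_x\|\psi(x)\|_m<\infty$. For $\eta>0$, we set $[\psi]_\eta=\sup_{x\neq y}\|\psi(x)-\psi(y)\|_m/|x-y|^\eta$.
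\item Unless stated otherwise, constants depend only on $\alpha$, $m$, the constant $c$ of the scheme and a bound $M$ on the $\C^\alpha$ norms of the drifts. Further dependence is shown by a subscript. Small positive constants are denoted by $c_0$.
\end{itemize}

\subsection{Solutions and the numerical scheme}

We use the notion of solution of \cite{ABLM,BM}.

\begin{definition}\label{def:sol}
An adapted field $u$, continuous on $(0,1]\times\T$, is a solution of \eqref{eq:spde} if $V_t:=u_t-P_t\psi_0-O_t$ satisfies
\[
\sup_{t,x}\Big|\int_0^t\!\int_\T p_{t-r}(x-y)\,b^k(u_r(y))\dd y\dd r-V_t(x)\Big|\longrightarrow0\quad\text{in probability}
\]
for every sequence $b^k\in\C_b^\infty$ converging to $b$ in $\C^{\alpha-}$. It is strong if it is adapted to the completed filtration of $\xi$. It belongs to the class $\mathcal V(5/8)$ if, for all $q<\infty$, $\sup_{t,x}\|u_t(x)\|_q<\infty$ and $\|V_t(x)-P_{t-s}V_s(x)\|_q\le C_q(t-s)^{5/8}$.
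\end{definition}

Fix $c\in(0,1/2)$. For $n\ge1$, let $h=c(2n)^{-2}$ and $\T_n=(2n)^{-1}\mathbb Z/\mathbb Z$. Denote by $t_h\in h\mathbb Z$ and $x_n\in\T_n$ the closest grid points to the left of $t$ and $x$. Let $\Pi$ be the Markov matrix on $\T_n$ given by
\[
\Pi g(x)=c\,g\big(x+\tfrac1{2n}\big)+(1-2c)\,g(x)+c\,g\big(x-\tfrac1{2n}\big).
\]

\begin{definition}
The tamed Euler finite-difference scheme with drift $f$ is defined on the grid by $u_0^n=\psi_0$ and
\[
u^n_{t+h}(x)=\Pi u^n_t(x)+h\,f(u^n_t(x))+2n\,\xi\big([t,t+h]\times[x,x+\tfrac1{2n}]\big).
\]
It is extended to $[0,1]\times\T$ by $u^n_t(x)=u^n_{t_h}(x_n)$.
\end{definition}
On the grid, this is the scheme of \cite{GHR}.

\subsection{Main results}

Our only assumption on the reaction term is
\begin{equation}\label{H}
b\in\C^\alpha\quad\text{for some }\alpha\in(-\tfrac32,0).\tag{H}
\end{equation}

\begin{theorem}\label{thm:wp}
Assume \eqref{H} and let $\psi_0$ be an initial condition.
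\begin{enumerate}[label=(\alph*)]
\item Equation \eqref{eq:spde} has a solution $u$ with the following property. If $b^k\in\C_b^\infty$ converges to $b$ in $\C^{\alpha-}$, the solutions $u^k$ with drift $b^k$ satisfy $\sup_{t,x}\|u^k_t(x)-u_t(x)\|_m\to0$. Moreover, for all $q<\infty$,
\begin{equation}\label{eq:reg}
\|V_t(x)-P_{t-s}V_s(x)\|_{q|s}\le C_q(t-s)^{1+\frac\alpha4}\quad\text{a.s.}
\end{equation}
\item If $\psi_0$ is deterministic, then $u$ is a strong solution in $\mathcal V(5/8)$, and every solution in this class driven by $\xi$ is equal to $u$.
\end{enumerate}
\end{theorem}

From now on, $u$ is this solution. Under the assumptions of \cite{GHR}, the exponent in \eqref{eq:reg} is at least $3/4$, so $u$ is the solution considered there. The following is our main result.

\begin{theorem}\label{thm:main}
Assume \eqref{H}. Let $\eta\in(0,1/2]$ and $[\psi_0]_\eta<\infty$. Let $\beta\in\C^\alpha$ with $\|b\|_{\C^\alpha},\|\beta\|_{\C^\alpha}\le M$, and let $u^n$ be the scheme with drift $G_{1/n}\beta$. Then for all $n\ge1$,
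\[
\sup_{t\in[0,1],\,x\in\T}\|u_t(x)-u^n_t(x)\|_m\le C\,(1+[\psi_0]_\eta)\,n^{\frac12-\eta}\Big(n^{-\frac12}+\|b-\beta\|_{\C^{\alpha-1}}\Big).
\]
\end{theorem}

Taking $\beta=b$ gives the rate.

\begin{corollary}\label{cor:main}
Assume \eqref{H}. The scheme with drift $G_{1/n}b$ satisfies, for $\eta\in(0,1/2]$,
\begin{equation}\label{eq:rate}
\sup_{t\in[0,1],\,x\in\T}\|u_t(x)-u^n_t(x)\|_m\le C\,(1+[\psi_0]_{\eta})\,n^{-\eta}.
\end{equation}
\end{corollary}

\begin{remark}
\begin{itemize}[leftmargin=*,itemsep=1pt]
\item The corollary covers finite signed measures, bounded measurable functions and all the drifts of \cite{GHR}. The limit case $\alpha=-1$ plays no special role.
\item The choice $\beta=G_{1/k-1/n}b$ covers the drifts $G_{1/k}b$ for $k\le n$. For $\eta=1/2$, the error is then at most $C(1+[\psi_0]_{1/2})k^{-1/2}$.
\item In \cite[Section 2.4]{GHR}, the exponent $\frac1{2(1-\alpha)}$ is shown to be the best that can be extracted from the upper bound proved there, which contains the term $\|b^k\|_\infty n^{-1/2+\eps}$. Theorem \ref{thm:main} removes the factor $\|b^k\|_\infty$, and this allows a weaker mollification.
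\end{itemize}
\end{remark}

\subsection{Optimality of the rate and of the range}

\begin{theorem}\label{thm:opt}
\begin{enumerate}[label=(\alph*)]
\item \underline{The rate}. Assume \eqref{H}. For $n$ large enough, every $t\in h\mathbb Z\cap(0,1]$, every $x\in\T$ and every random variable $Y$ that is measurable with respect to $\F_0$ and the values of $\xi$ on the cells of the grid,
\[
\|u_t(x)-Y\|_2\ge c_0\,n^{-\frac12}.
\]
\item \underline{The range}. Let $\alpha\in[-2,-3/2)$. There are drifts $b_n\in\C^\infty_b$ and initial conditions $\psi_n$ such that $\sup_n(\|b_n\|_{\C^\alpha}+[\psi_n]_{1/2})<\infty$ and the following holds. For large $n$, the solution with drift $b_n$ and the scheme with drift $G_{1/n}b_n$, both started from $\psi_n$, satisfy
\[
\sup_{t,x}\|u_t(x)-u^n_t(x)\|_1\ge c_0\,(n\log n)^{-(2+\alpha)}.
\]
In particular, \eqref{eq:rate} with $\eta=1/2$ is false for every $\alpha<-3/2$.
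\end{enumerate}
\end{theorem}

\begin{proof}
(a) The obstruction is the one found in \cite{DG}. Let $g(r,y)=\one_{[t-h,t)}(r)\,p_{t-r}(x-y)$. By \eqref{eq:reg}, $u_t(x)=P_hu_{t-h}(x)+\xi(g)$ up to an error of order $h^{1+\alpha/4}=o(n^{-1/2})$ in $L^2(\Omega)$. Let $\bar g$ be the cell average of $g$. Then $\xi(g-\bar g)$ is independent of the $\sigma$-algebra generated by $\F_{t-h}$ and the cell values. It therefore suffices to bound $\|g-\bar g\|_{L^2}$ from below. We have $0\le\bar g\le2n$ and $\int\bar g(r,y)\dd y=1$ for $r\in[t-h,t)$. Restricting to $r>t-\vartheta h$, we get
\[
\|g-\bar g\|_{L^2}\ge(\vartheta h/2\pi)^{1/4}-(2n\vartheta h)^{1/2}.
\]
This is at least $c_0n^{-1/2}$ for a small fixed $\vartheta$.

(b) Let $\omega=\lceil3\sqrt{n\log n}\,\rceil$, $A=\omega^{-\alpha-1}\le\omega$ and
\[
B(y)=A\big(\cos(\omega y)+\cos((\omega+1)y)\big),\qquad b_n=B'.
\]
Then $\|b_n\|_{\C^\alpha}\le C$ and $\|G_{1/n}b_n\|_\infty\le C\omega^2e^{-\omega^2/2n}\le C/n$.

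Let $\mathsf b$ be a standard Brownian bridge divided by $\sqrt2$, and $\mathsf w=\mathsf b-\int_\T\mathsf b$. Let $a$ be independent and uniform on $[0,2\pi)$, and set $\psi=a+\mathsf w$. Let $\psi_n$ have the law of $\psi$ reweighted by a density proportional to $\exp(2\int_\T B(\psi))$. Modulo constants in $2\pi\mathbb Z$, this Gibbs measure is invariant for \eqref{eq:spde}. Indeed, this is the usual formula for the spectral Galerkin approximations, which are finite-dimensional gradient diffusions. It passes to the limit because $B$ is bounded and $b_n$ is Lipschitz.

We first check that, for each $q\in\R$,
\begin{equation}\label{eq:expmom}
\EE\exp\Big(q\int_\T B(\psi)\Big)\le C_q.
\end{equation}
Modulo $2\pi$, $\psi$ is the sum of $\mathsf b$ and an independent constant. On each half of $[0,1]$, the law of $\mathsf b$ has a bounded density with respect to that of a Brownian motion $X$ of variance $1/2$, run from the endpoint. By It\^o's formula, for any starting point of $X$,
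\[
\Big|\int_0^{1/2}\cos(\omega X_x)\dd x+\frac4\omega\int_0^{1/2}\sin(\omega X_x)\dd X_x\Big|\le\frac8{\omega^2},
\]
and the same holds with $\omega+1$. Since $A\le\omega$, the exponential martingale bound and H\"older's inequality give \eqref{eq:expmom}. The normalising constant of the Gibbs measure is at least $1$ by Jensen's inequality. Hence $[\psi_n]_{1/2}\le C$ by the Cauchy--Schwarz inequality.

Now expand the exponential in $\EE[\cos(a)\exp(2\int B(\psi))]$. Every term is nonnegative, because integrating over $a$ leaves only characteristic functions of centred Gaussian variables. Keeping a part of the quadratic term, and using \eqref{eq:expmom}, we find
\[
\mathsf m:=\EE\cos\Big(\int_\T\psi_n\Big)\ge c_0A^2\iint e^{-\frac12\Var((\omega+1)\mathsf w(y)-\omega\mathsf w(x))}\dd x\dd y\ge c_0A^2\omega^{-2}=c_0\,\omega^{-2\alpha-4}.
\]
Here we used that the variance is at most $\omega^2|x-y|+C$.

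Let $t=1_h\ge1/2$. By invariance, $\EE\cos(\int u_t)=\mathsf m$. Summing the scheme over $\T_n$ gives $\int u^n_t=\int\psi_n+\xi([0,t]\times\T)$, up to an error of order $n^{-1/2}$ in $L^1(\Omega)$. Thus $\EE\cos(\int u^n_t)\le e^{-t/2}\mathsf m+Cn^{-1/2}$, and
\[
\sup_x\|u_t(x)-u^n_t(x)\|_1\ge(1-e^{-1/4})\,\mathsf m-Cn^{-1/2}.
\]
The claim follows since $2+\alpha<1/2$. The same examples are bounded in $\C^{\alpha'}$ for all $\alpha'<\alpha$.
\end{proof}

\section{Convergence of the tamed Euler finite-difference scheme}\label{sec:conv}

In the rest of the paper, $\alpha\in(-3/2,0)$ and $\kappa:=3+2\alpha>0$. Space-time points are written $z=(t,x)$ and $w=(r,y)$.

\subsection{Organisation of the proofs}

We treat the equation and the scheme at the same time. A \emph{model} is a triple $(\nu,\beta,\psi)$, where $\|\beta\|_{\C^\alpha}\le M$ and $\psi$ is an initial condition, of one of the following two types.
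\begin{itemize}[leftmargin=*,itemsep=1pt]
\item Continuous: $\nu=0$, $\beta\in\C_b^\infty$, $p(z,w)=\one_{r<t}\,p_{t-r}(x-y)$ and $I(z)=P_t\psi(x)$.
\item Discrete: $\nu=n^{-1/2}$, $p(z,w)=\one_{r<t_h}\,2n\,\Pi^{(t_h-r_h)/h-1}(x_n,y_n)$ and $I(z)=\Pi^{t_h/h}\psi(x_n)$.
\end{itemize}
In both cases $f:=G_{\nu^2}\beta$ belongs to $\C_b^\infty$. The solution $U$ of the equation, or of the scheme, with drift $f$ satisfies
\[
U(z)=I(z)+\int p(z,w)\big(f(U(w))\dd w+\xi(\mathrm dw)\big),
\]
where the integral is over $[0,1]\times\T$. For $0\le s\le s'\le t$, define
\begin{gather*}
W_{s,s'}(z)=\int\one_{[s,s')}(r)\,p(z,w)\,\xi(\mathrm dw),\qquad N_{s,s'}(z)=\int\one_{[s,s')}(r)\,p(z,w)f(U(w))\dd w,\\
\mu_s(z)=I(z)+W_{0,s}(z)+N_{0,s}(z),\qquad v_s(z)=\nu^2+\Var W_{s,t}(z),\qquad f_s=f^z_s=G_{v_s(z)}\beta.
\end{gather*}
Thus $\mu_t(z)=U(z)$ and $f_t=f$. If the drift were switched off after time $s$, the conditional mean of $f(U(z))$ would be $f_s(\mu_s(z))$. The remainder is
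\[
R_s(z)=\EE^sf(U(z))-f_s(\mu_s(z))=\EE^s\big[f(\mu_s+W_{s,t}+N_{s,t})-f(\mu_s+W_{s,t})\big](z).
\]
In particular,
\begin{equation}\label{eq:crude}
|R_s(z)|\le\|f'\|_\infty\|f\|_\infty(t-s).
\end{equation}

We compare two models driven by the same noise. The objects of the second one carry a tilde, and $\delta Y=Y-\tilde Y$.

\begin{proposition}\label{prop:comp}
Assume that $\Lambda:=1+[\psi]_{1/2}+[\tilde\psi]_{1/2}<\infty$. Let $\eps>0$ satisfy $\eps\ge\max(\nu,\tilde\nu,\|\delta\beta\|_{\C^{\alpha-1}})$. Then
\[
\sup_z\|\delta U(z)\|_m\le C\big(\Lambda\eps+[\delta\psi]_0\big).
\]
\end{proposition}

The proof uses a class of test functions modelled on the heat kernel. For a function $\phi$ on $\T$, let $|\phi|_\ell=\|\phi\|_{L^1}+\ell\,\|\phi\|_{L^2}$. We say that a deterministic function $\varphi$ on $[0,1]\times\T$ belongs to $\K_T$ if, for some $t\le T$,
\[
\varphi(r,\cdot)=0\ \text{ for } r\ge t,\qquad|\varphi(r,\cdot)|_{(t-r)^{1/4}}\le1\ \text{ for } r<t.
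\]
If $\varphi\in\K_T$ and $T'\le T$, then $\varphi\one_{r<T'}\in\K_{T'}$. We say that $\varphi$ has \emph{scale} $\ell$ if it vanishes for $r$ outside some interval $[s,s+\ell^4]$. In that case $\|\varphi\|_{L^2}\le\sqrt2\,\ell$. By \eqref{eq:pnorm}, $p(z,\cdot)\in C\K_t$.

\begin{proposition}\label{prop:apriori}
In any model, $|R_s(z)|\le C(t-s)^{\kappa/4}$ a.s. Let $\bar f=G_{\nu^2}\bar\beta$ with $\bar\beta\in\C^\alpha$, and $\bar\beta\in\C^\infty_b$ if $\nu=0$. If $\varphi\in\K_1$ vanishes outside $[s,s+\ell^4]$ and $q<\infty$, then
\[
\Big\|\int\varphi\,\bar f(U)\Big\|_{q|s}\le C_q\|\bar\beta\|_{\C^\alpha}\,\ell^{4+\alpha}\quad\text{a.s.}
\]
\end{proposition}

In the setting of Proposition \ref{prop:comp}, fix $T\le1$ and $\ell_0\in(0,1]$, and define
\begin{align*}
\rho=\rho(T)&=\Lambda\eps+[\delta\psi]_0+\sup_{\varphi\in\K_T}\Big\|\int\varphi\,\delta[f(U)]\Big\|_m,\\
\mathsf n&=\sup\Big\{\ell^{-3-\alpha}\Big\|\int\varphi\,\delta[f(U)]\Big\|_m:\ \varphi\in\K_T\text{ has scale }\ell\le\ell_0\Big\},\\
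\mathsf r&=\sup\big\{L^{1-\kappa}\|\delta R_s(z)\|_m:\ t\le T,\ 0<L=(t-s)^{1/4}\le\ell_0\big\},\\
\Theta&=\rho+\mathsf n+\mathsf r.
\end{align*}
These quantities are finite, by the boundedness of $f,\tilde f$ and by \eqref{eq:crude}.

\begin{proposition}\label{prop:key}
With a constant that does not depend on $T$ or $\ell_0$,
\[
\text{(a)}\quad\mathsf n\le C(\rho+\ell_0^{3+\alpha}\Theta),\qquad\qquad\text{(b)}\quad\mathsf r\le C(\rho+\ell_0^{3+\alpha}\Theta).
\]
\end{proposition}

Propositions \ref{prop:apriori} and \ref{prop:key}(a) are proved in Section \ref{sec:first}, and Proposition \ref{prop:key}(b) in Section \ref{sec:second}.

\subsection{Proof of Proposition \ref{prop:comp}}

Fix $\ell_0$ small enough to absorb $\mathsf n+\mathsf r$ in Proposition \ref{prop:key}. Then $\mathsf n\le C\rho(T)$ for all $T$. Let $\ell\le\ell_0$ and cut $\varphi\in\K_T$ at time $T-\ell^4$. This gives
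\[
\rho(T)\le\rho(T-\ell^4)+C\ell^{3+\alpha}\rho(T),
\]
where $\rho(T)=\Lambda\eps+[\delta\psi]_0$ for $T\le0$. For a small fixed $\ell$, we get $\rho(T)\le2\rho(T-\ell^4)$. Hence $\rho(1)\le C(\Lambda\eps+[\delta\psi]_0)$. Finally, $\|\delta U(z)\|_m\le C\rho(1)$ by Lemma \ref{lem:lin}(a). \qed

\subsection{Proofs of Theorems \ref{thm:wp} and \ref{thm:main}}

Consider two continuous models with the same drift, and let $\eps\to0$ in Proposition \ref{prop:comp}. We obtain
\begin{equation}\label{eq:lip}
\sup_z\|\delta U(z)\|_m\le C[\delta\psi]_0
\end{equation}
whenever $[\psi]_{1/2}$ and $[\tilde\psi]_{1/2}$ are finite. This extends to the case where only $[\psi]_\eta$ and $[\tilde\psi]_\eta$ are finite, for some $\eta>0$. Indeed, $[P_s\psi-\psi]_0\to0$ as $s\to0$, and for a fixed smooth drift the solution depends continuously on $\psi$ by Gr\"onwall's lemma.

\paragraph{Proof of Theorem \ref{thm:wp}(a).}
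Fix $s\in(0,1)$. By Proposition \ref{prop:apriori}, $u^k_t$ differs from $P_t\psi_0+O_t$ by at most $Cs^{1+\alpha/4}$ in $L^m$ for $t\le s$. Let $u^{k,s}$ be the solution with drift $b^k$ started at time $s$ from $P_s\psi_0+O_s$. Both this initial condition and $u^k_s$ have a finite seminorm $[\cdot]_{1/2}$, and the former does not depend on $k$. On $[s,1]$, \eqref{eq:lip} and Proposition \ref{prop:comp} give
\[
\|u^k(z)-u^{k,s}(z)\|_m\le Cs^{1+\frac\alpha4},\qquad\|u^{k,s}(z)-u^{j,s}(z)\|_m\le C_{s,\psi_0}\|b^k-b^j\|_{\C^{\alpha-1}}.
\]
Hence $(u^k)$ is a Cauchy sequence for $\sup_z\|\cdot\|_m$. By interlacing, its limit $u$ does not depend on the sequence $(b^k)$. Taking $b^k=G_{1/k}b$, Proposition \ref{prop:apriori} and Fatou's lemma give \eqref{eq:reg}.

Let $\alpha'\in(-3/2,\alpha)$. For $g\in\C_b^\infty$, set $V^g[u^k](z)=\int p(z,w)g(u^k(w))\dd w$. Let $r\le t$ and $\tau=(t-r)^{1/4}+|x-y|^{1/2}$. We apply Proposition \ref{prop:apriori} with exponent $\alpha'$, once to the times after $r-\tau^4$, and then to dyadic intervals before that time, where \eqref{eq:pinc} holds. This gives
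\[
\|V^g[u^k](z)-V^g[u^k](w)\|_q\le C_{q,\alpha'}\|g\|_{\C^{\alpha'}}\Big(\tau^{4+\alpha'}+\sum_{\ell\in2^{\mathbb N/4}\tau,\ \ell\le1}\frac{\tau^2}{\ell^2}\,\ell^{4+\alpha'}\Big)\le C_{q,\alpha'}\|g\|_{\C^{\alpha'}}\tau^2 .
\]
Take $g=b^k-b^j$ and let $k\to\infty$. Since $V^{b^k}[u^k]=u^k-P\psi_0-O$, the increments of $V-V^{b^j}[u]$ are bounded in $L^q$ by $C_{q,\alpha'}\|b-b^j\|_{\C^{\alpha'}}\tau^2$. This field vanishes at $t=0$. By Kolmogorov's criterion, $V$ has a continuous version and $V^{b^j}[u]\to V$ uniformly, in probability. So $u$ is a solution.

\paragraph{Proof of Theorem \ref{thm:wp}(b).}
The $u^k$ are strong solutions, hence so is $u$. By \eqref{eq:reg}, $u$ belongs to $\mathcal V(5/8)$. We now use \cite[Theorem 2.6(i)]{BM}: for $b\in\C^\alpha$ with $\alpha>-3/2$ and a bounded measurable $\psi_0$, all solutions in $\mathcal V(5/8)$ have the same law. (That paper uses $\frac12\Delta$; the map $u_t\mapsto\sqrt2\,u_{t/2}$ converts one normalisation into the other.)

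We conclude as in \cite{Ch}. Let $\bar u$ be another solution in the class. By Definition \ref{def:sol}, $O$ is recovered from $u$ and from $\bar u$ as the limit in probability of the same functionals. Hence $(u,O)$ and $(\bar u,O)$ have the same law. Since $u$ is a measurable function of $\xi=(\partial_t-\Delta)O$, the field $\bar u$ is the same function of $\xi$. \qed

\paragraph{Proof of Theorem \ref{thm:main}.}
Let $\psi$ be the piecewise linear interpolation of $\psi_0$ on $\T_n$. Then
\[
[\psi]_{1/2}\le C[\psi_0]_\eta\,n^{\frac12-\eta},\qquad[\psi-\psi_0]_0\le C[\psi_0]_\eta\,n^{-\eta}.
\]
The scheme is unchanged if $\psi_0$ is replaced by $\psi$. Let $b^k=G_{1/k}b$. Apply Proposition \ref{prop:comp} to the models $(0,b^k,\psi)$ and $(n^{-1/2},\beta,\psi)$ with $\eps=n^{-1/2}+\|b^k-\beta\|_{\C^{\alpha-1}}$. Apply \eqref{eq:lip} to the models $(0,b^k,\psi)$ and $(0,b^k,\psi_0)$. Add the two bounds and let $k\to\infty$, using \eqref{eq:heat} and Theorem \ref{thm:wp}(a). \qed

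\section{Regularisation in time and space, and the bound on $\mathsf n$}\label{sec:first}

\subsection{Decomposition along dyadic lags}

Fix $s$. For $z=(t,x)$ with $t>s$ and $j\ge0$, set
\[
s_j=t-2^{-j}(t-s),\qquad l_j=(t-s_j)^{1/4},\qquad A_j=\mu_{s_j}+W_{s_j,s_{j+1}},\qquad N_j=N_{s_j,s_{j+1}},
\]
all fields being evaluated at $z$. Then $\mu_{s_{j+1}}=A_j+N_j$ and $\EE^{s_j}f_{s_{j+1}}(A_j)=f_{s_j}(\mu_{s_j})$. Therefore
\begin{equation}\label{eq:rec}
R_{s_j}=\EE^{s_j}Y_j,\qquad Y_j:=R_{s_{j+1}}+f_{s_{j+1}}(A_j+N_j)-f_{s_{j+1}}(A_j).
\end{equation}
We also have $f(U(z))=\EE^sf(U(z))+\sum_{j\ge0}X_j(z)$ in every $L^q$, where
\begin{equation}\label{eq:dec}
X_j:=(\EE^{s_{j+1}}-\EE^{s_j})f(U(z))=\big[f_{s_{j+1}}(A_j)-f_{s_j}(\mu_{s_j})\big]+\big[Y_j-\EE^{s_j}Y_j\big].
\end{equation}

\begin{lemma}\label{lem:lag}
Let $q\ge2$, $\vartheta>-2$ and $j\ge0$, and let $\varphi\in\K_1$ vanish outside $[s,s+\ell^4]$. Suppose that, for $z$ in the support of $\varphi$, the variable $X(z)$ is $\F_t$-measurable, $\EE^{s_j}X(z)=0$ and $\|X(z)\|_{q|s}\le l_j^\vartheta$. Then
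\[
\Big\|\int\varphi X\Big\|_{q|s}\le C_{q,\vartheta}\,2^{-j(2+\vartheta)/4}\,\ell^{4+\vartheta}.
\]
The same holds with unconditional norms.
\end{lemma}

\begin{proof}
Cut $[s,s+\ell^4]$ into $2^j$ intervals of length $\tau=2^{-j}\ell^4$. Since $s_j\ge s\vee(t-\tau)$, the integrals over the even intervals form a martingale difference sequence, and so do those over the odd intervals. By the Burkholder, Minkowski and Cauchy--Schwarz inequalities, the left-hand side is at most
\[
C_q\Big(\tau\int_s^{s+\ell^4}\big(2^{-j}(t-s)\big)^{\vartheta/2}\dd t\Big)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

Let $\ell_1\in(0,1]$. Let $\mathsf a$ be the smallest constant such that $\|\int\varphi f(U)\|_{2|s}\le\mathsf a\,\ell^{4+\alpha}$ a.s.\ for all $s$, all $\ell\le\ell_1$ and all $\varphi\in\K_1$ vanishing outside $[s,s+\ell^4]$. It is finite because $f$ is bounded.

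Identities \eqref{eq:rec} and \eqref{eq:dec} remain true if $f_s$ and $R_s$ are built from $\bar\beta$, the process $U$ being unchanged. Call these objects $\bar f_s$ and $\bar R_s$, and assume by homogeneity that $\|\bar\beta\|_{\C^\alpha}=1$. Let $t-s\le\ell_1^4$. As in \eqref{eq:crude}, $\bar R_{s_j}\to0$ uniformly. Iterating \eqref{eq:rec} and using \eqref{eq:fs}, we get
\begin{equation}\label{eq:Rbound}
|\bar R_s(z)|\le C\sum_{j\ge0}l_j^{\alpha-1}\,\mathsf a\,l_j^{4+\alpha}\le C\mathsf a\,(t-s)^{\kappa/4},
\end{equation}
since $\kappa>0$. Hence $|\EE^s\bar f(U(z))|\le C(1+\mathsf a\ell_1^{3+\alpha})(t-s)^{\alpha/4}$, and $|X_j|\le C(1+\mathsf a\ell_1^{3+\alpha})\,l_j^\alpha$. Lemma \ref{lem:lag} with $\vartheta=\alpha$, summed over $j$, yields
\[
\Big\|\int\varphi\,\bar f(U)\Big\|_{q|s}\le C_q(1+\mathsf a\ell_1^{3+\alpha})\,\ell^{4+\alpha},\qquad\ell\le\ell_1 .
\]
The case $\bar f=f$, $q=2$ reads $\mathsf a\le C(1+\mathsf a\ell_1^{3+\alpha})$. Thus $\mathsf a\le C$ for a small fixed $\ell_1$. Larger scales follow by cutting the time interval into a bounded number of pieces. Then \eqref{eq:Rbound} holds for all $s<t$ with a constant in place of $\mathsf a$. \qed

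\subsection{Bounds on $\mu$, $W$ and $N$}

For $r<t$, we write from now on
\begin{equation}\label{eq:dD}
d=(t-r)^{1/4},\qquad D=d\vee\nu,\qquad\lambda=1+|x-y|/D^2 .
\end{equation}
If $d\ge\eps$, then $D=d$ and $\lambda$ is the same in both models. For a field $Y$, we set $Y_-=Y(z)-Y(w)$.

\begin{lemma}\label{lem:lin}
Let $t\le T$ and $q<\infty$.
\begin{enumerate}[label=(\alph*)]
\item For $s\le t$, $\|\delta\mu_s(z)\|_m\le C\rho$. If $s\le s'\le t$ and $s'-s\le\ell^4\le\ell_0^4$, then
\[
\|N_{s,s'}(z)\|_{q|s}\le C_q\ell^{4+\alpha},\qquad\|\delta N_{s,s'}(z)\|_m\le C\ell^{3+\alpha}\Theta.
\]
\item Let $D\le\ell\le\ell_0$, $\sigma'=r-\ell^4$ and $0\le\sigma\le\sigma'\le\sigma+\ell^4$. Write $W=W_{\sigma,\sigma'}$ and $N=N_{\sigma,\sigma'}$. Then
\[
\|(\mu_\sigma)_-\|_m+\|W_-\|_2\le C\Lambda\lambda D^2/\ell,\qquad\|N_-\|_{q|\sigma}\le C_q\lambda D^2\ell^{2+\alpha}.
\]
If moreover $d\ge\eps$, then
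\[
\|\delta(\mu_\sigma)_-\|_m+\|\delta W_-\|_2\le C\lambda\rho\,d/\ell,\qquad\|\delta N_-\|_m\le C\lambda\,d\,\ell^{2+\alpha}\Theta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bound on $N$ is Proposition \ref{prop:apriori}. Write $\delta N=\int p\,\delta[f(U)]+\int\delta p\,\tilde f(\tilde U)$, both integrals being over $[s,s')$. The first is at most $C\rho$, and at most $C\ell^{3+\alpha}\mathsf n$. Cut the second according to whether $d>\ell$, or $d\in(2^{-1/4}\ell',\ell']$ with $\ell'=2^{-i/4}\ell$, $i\ge0$. By \eqref{eq:pnorm}, $\delta p$ belongs to $C(\eps/\ell')\K_T$ on each piece and has scale $\ell'$ there, with $\ell'=\ell$ for the first piece. By Proposition \ref{prop:apriori}, the second integral is at most $C\eps\sum\ell'^{3+\alpha}\le C\eps\ell^{3+\alpha}$. This computation holds for all $\ell\le1$. Together with Lemmas \ref{lem:gauss} and \ref{lem:init}, it also gives the bound on $\delta\mu_s$.

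(b) Suppose that $\varphi(r',\cdot)$ vanishes for $r'\ge\sigma'$ and that $|\varphi(r',\cdot)|_{\ell'}\le\ell'^{-2}$, where $\ell'=(r-r')^{1/4}$. Then
\[
\ell^2\varphi\in\K_T,\qquad\|\varphi\|_{L^2}\le C/\ell,\qquad\Big\|\int\varphi f(U)\Big\|_m\le C.
\]
The last bound follows from Proposition \ref{prop:apriori} on dyadic intervals, since $2+\alpha>0$. By \eqref{eq:pinc} and \eqref{eq:pnorm}, the restrictions of $p_-/(C\lambda D^2)$ and $\delta p_-/(C\eps^2)$ to times before $\sigma'$ are such functions. This gives the bounds on $W_-$ and $N_-$, and, with Lemma \ref{lem:init}, the bound on $(\mu_\sigma)_-$. Splitting the differences as in (a), and using Lemma \ref{lem:init} again, we find
\begin{align*}
\|\delta(\mu_\sigma)_-\|_m+\|\delta W_-\|_2&\le C\big(\lambda\rho\,d/\ell+\eps^2/\ell+\lambda(d/\ell)^2\rho\big),\\
\|\delta N_-\|_m&\le C\big(\lambda(d/\ell)^2\ell^{3+\alpha}\mathsf n+(\eps/\ell)^2\ell^{4+\alpha}\big).
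\end{align*}
We conclude with $\eps\le d\le\ell$ and $\eps\le\rho$.
\end{proof}

We shall use two elementary facts. If $Y'$ is $\F_\sigma$-measurable, $Y''$ is centred Gaussian and $\|N\|_{2m|\sigma}\le a$ a.s.\ for a constant $a$, then
\begin{equation}\label{eq:prod}
\|(Y'+Y'')N\|_m\le Ca\big(\|Y'\|_m+\|Y''\|_2\big).
\end{equation}
For a smooth function $g$,
\begin{equation}\label{eq:four}
|g(A+N)-g(A)-g(\tilde A+\tilde N)+g(\tilde A)|\le\|\nabla g\|_\infty|\delta N|+\|\nabla^2g\|_\infty|\delta A|\,|N|.
\end{equation}

\subsection{Proof of Proposition \ref{prop:key}(a)}

Let $\varphi\in\K_T$ vanish outside $[s,s+\ell^4]$, with $\ell\le\ell_0$. We bound the three contributions to $\int\varphi\,\delta[f(U)]$ given by \eqref{eq:dec}.

\paragraph{The conditional mean.}
By \eqref{eq:fs} and Lemma \ref{lem:lin},
\[
\|\delta\EE^sf(U(z))\|_m\le C\rho\,(t-s)^{(\alpha-1)/4}+\mathsf r\,(t-s)^{(\kappa-1)/4}.
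\]
Its integral against $|\varphi|$ is at most $C\ell^{3+\alpha}(\rho+\ell^{3+\alpha}\mathsf r)$.

\paragraph{The terms $Y_j-\EE^{s_j}Y_j$.}
By \eqref{eq:fs}, \eqref{eq:prod}, \eqref{eq:four} and Lemma \ref{lem:lin},
\[
\|\delta Y_j\|_m\le C\big(l_j^{\kappa-1}\mathsf r+l_j^{\alpha-1}l_j^{3+\alpha}\Theta+l_j^{\alpha-2}\rho\,l_j^{4+\alpha}\big)\le C\,l_j^{\kappa-1}\Theta.
\]
Lemma \ref{lem:lag} with $\vartheta=\kappa-1$ bounds the total contribution by $C\ell^{3+\kappa}\Theta=C\ell^{2(3+\alpha)}\Theta$.

\paragraph{The Gaussian terms.}
Here Lemma \ref{lem:lag} would require $\alpha-1>-2$, so we also average in space. The martingale $r\mapsto W_{s_j,r}(z)$ has quadratic variation $v_{s_j}-v_r$, and $\partial_vG_v\beta=\frac12(G_v\beta)''$. It\^o's formula therefore gives
\[
\sum_{j\ge0}\big[f_{s_{j+1}}(A_j)-f_{s_j}(\mu_{s_j})\big]=\int\one_{r\ge s}\,g(z,w)\,p(z,w)\,\xi(\mathrm dw),
\]
where $g(z,w)=f_r'(\mu_{s_j}(z)+W_{s_j,r}(z))$ for $r\in[s_j,s_{j+1})$. This integrand is adapted. By \eqref{eq:fs} and Lemma \ref{lem:lin},
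\[
\|\delta(gp)(z,w)\|_m\le\mathsf k(z,w):=C\,d^{\alpha-2}\big(\rho\,p(z,w)+d\,|\delta p(z,w)|\big).
\]
Restrict $\mathsf k$ to $s\le r<t\le s+\ell^4$. By \eqref{eq:pnorm}, its integrals in $z$ and in $w$ are both at most
\[
C\rho\int_0^{\ell^4}\tau^{(\alpha-2)/4}\dd\tau\le C\rho\,\ell^{2+\alpha}.
\]
We use the stochastic Fubini theorem, the Burkholder and Minkowski inequalities, and then Schur's test. The contribution of the Gaussian terms is at most
\[
C\Big\|\int|\varphi(z)|\,\mathsf k(z,\cdot)\dd z\Big\|_{L^2}\le C\rho\,\ell^{2+\alpha}\|\varphi\|_{L^2}\le C\rho\,\ell^{3+\alpha}.
\]
Adding the three bounds proves the claim. \qed

\section{Second-order cancellation, and the bound on $\mathsf r$}\label{sec:second}

It\^o's formula applied to $r\mapsto f_r(\mu_r(z))$ gives
\begin{equation}\label{eq:duhamel}
R_s(z)=\int\one_{r\ge s}\,p(z,w)\,\EE^sH(z,w)\dd w,\qquad H(z,w)=f_r'(\mu_r(z))\,f(U(w)),
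\end{equation}
where $f_r=f_r^z$. In this section, $s<r<t\le T$ and $L=(t-s)^{1/4}$. We keep the notation \eqref{eq:dD} and set $\ud=\min(t-r,r-s)^{1/4}$. The symbol $\lesssim$ allows a factor $C\lambda^J$, with $J$ depending only on $\alpha$.

\emph{All statements about differences $\delta$ assume $d\ge\eps$. The other statements hold in each model separately, for every $d$.}

\begin{proposition}\label{prop:two}
If $\eps\le L\le\ell_0$, then
\[
\|\EE^sH\|_m\lesssim\Lambda\,\ud^{2\alpha}L^{-1},\qquad\|\delta\EE^sH\|_m\lesssim\ud^{2\alpha-1}L^{-1}\big(\rho+L^{3+\alpha}\Theta\big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:key}(b)]
If $L\le\eps$, Proposition \ref{prop:apriori} gives $\|\delta R_s(z)\|_m\le CL^\kappa\le C\rho L^{\kappa-1}$. Let $\eps\le L\le\ell_0$. In the region $d<\eps$ of \eqref{eq:duhamel}, we bound the two models separately. In the region $d\ge\eps$, we write $\delta(p\,\EE^sH)=\delta p\,\EE^sH+\tilde p\,\delta\EE^sH$. The powers of $\lambda$ are absorbed by \eqref{eq:p1} and \eqref{eq:p2}. Since $\Lambda\min(1,\eps/d)\le\rho/\ud$, we obtain
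\[
\|\delta R_s(z)\|_m\le CL^{-1}\big(\rho+L^{3+\alpha}\Theta\big)\int_s^t\ud^{2\alpha-1}\dd r\le CL^{\kappa-1}\big(\rho+L^{3+\alpha}\Theta\big).
\]
The integral converges because $\alpha>-3/2$.
\end{proof}

It remains to prove Proposition \ref{prop:two}. We assume $\eps\le L\le\ell_0$, so that $D\le L$. For $\sigma\le r$ and $a\in\R^2$, let
\[
F_\sigma(a)=\EE\big[f_r'(a_1+W_{\sigma,r}(z))\,f(a_2+W_{\sigma,r}(w))\big],\qquad K_\sigma=F_\sigma(\mu_\sigma(z),\mu_\sigma(w)).
\]
Then $K_r=H$. For $\sigma<\sigma'\le r$, let $A$ and $N$ be the vectors formed by the values of $\mu_\sigma+W_{\sigma,\sigma'}$ and $N_{\sigma,\sigma'}$ at $z$ and $w$. As in \eqref{eq:rec},
\begin{equation}\label{eq:Kinc}
\EE^\sigma K_{\sigma'}-K_\sigma=\EE^\sigma\big[F_{\sigma'}(A+N)-F_{\sigma'}(A)\big].
\end{equation}
Let $\Psi(\cdot,\Sigma)$ be the convolution of $\beta\otimes\beta$ with the centred Gaussian law of covariance $\Sigma$. Then $F_\sigma=\partial_1\Psi(\cdot,\Sigma_\sigma)$, where $\Sigma_\sigma$ is the covariance of the pair $(Z_1,Z_2)$ of Lemma \ref{lem:cov}. Recall that
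\begin{equation}\label{eq:cov}
\frac{\mathrm d}{\mathrm d\tau}\Psi(\cdot,\Sigma+\tau\Sigma')=\frac12\sum_{i,j}\Sigma'_{ij}\,\partial_i\partial_j\Psi(\cdot,\Sigma+\tau\Sigma').
\end{equation}
We treat separately the lags $r-\sigma$ that are shorter and longer than $D^4$. Set $\ell_*=D\wedge(r-s)^{1/4}$ and $\sigma_*=r-\ell_*^4$.

\subsection{Short lags}

\begin{lemma}\label{lem:short}
We have
\begin{align}
|K_{\sigma_*}|&\le CD^{\alpha-1}\ell_*^\alpha,&\|\delta K_{\sigma_*}\|_m&\le Cd^{\alpha-1}\ell_*^{\alpha-1}\rho,\label{eq:short1}\\
|\EE^{\sigma_*}H-K_{\sigma_*}|&\le CD^{\alpha-1}\ell_*^\kappa,&\|\delta(\EE^{\sigma_*}H-K_{\sigma_*})\|_m&\le Cd^{\alpha-1}\ell_*^{\kappa-1}\Theta.\label{eq:short2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Gaussian bounds.} Let $\sigma'=r-\ell^4$ with $\ell\le\ell_*$, and let $\Sigma^0=\diag(v_r(z),v_{\sigma'}(w))$. Let $\Sigma$ be a convex combination of $\Sigma^0$ and $\Sigma_{\sigma'}$, with the same weights in both models. By Lemmas \ref{lem:gauss} and \ref{lem:cov}(a), $\Sigma\ge c_0\diag(D^2,\ell^2)$. We may therefore smooth the two factors of $\beta\otimes\beta$ separately, and \eqref{eq:heat} gives
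\begin{equation}\label{eq:Psi}
|\partial_1^i\partial_2^j\Psi(\cdot,\Sigma)|\le C_{i,j}D^{\alpha-i}\ell^{\alpha-j},\qquad|\delta[\partial_1^i\partial_2^j\Psi(\cdot,\Sigma)]|\le C_{i,j}\frac\eps\ell\,d^{\alpha-i}\ell^{\alpha-j}.
\end{equation}
The second bound follows from the first if $\ell\le\eps$. If $\ell\ge\eps$, we first change $\beta$, using $\|\delta\beta\|_{\C^{\alpha-1}}\le\eps$, and then $\Sigma$, using \eqref{eq:cov} and the same two lemmas. Together with Lemma \ref{lem:lin}(a), this proves \eqref{eq:short1}.

\smallskip
\emph{A corrected telescoping sum.} Let $\Gamma_\sigma=f_r'(\mu_\sigma(z))$ and $Q_\sigma=K_\sigma+\Gamma_\sigma R_\sigma(w)$. As in \eqref{eq:crude}, $Q_\sigma-\EE^\sigma H\to0$ uniformly as $\sigma\uparrow r$. With $\sigma_j=r-2^{-j}\ell_*^4$, we thus have
\begin{equation}\label{eq:tele}
\EE^{\sigma_*}H-K_{\sigma_*}=\Gamma_{\sigma_*}R_{\sigma_*}(w)+\sum_{j\ge0}\EE^{\sigma_*}\big[\EE^{\sigma_j}Q_{\sigma_{j+1}}-Q_{\sigma_j}\big].
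\end{equation}
The first term satisfies the bounds \eqref{eq:short2}, by \eqref{eq:fs}, Proposition \ref{prop:apriori} and the definition of $\mathsf r$. Let $\sigma=\sigma_j$, $\sigma'=\sigma_{j+1}$, $\ell=(r-\sigma')^{1/4}$, $g=f^w_{\sigma'}$ and $A^\tau=A+\tau N$. By \eqref{eq:Kinc}, and by \eqref{eq:rec} at the point $w$,
\begin{equation}\label{eq:Qinc}
\begin{split}
\EE^\sigma Q_{\sigma'}-Q_\sigma=\EE^\sigma\Big[&(\Gamma_{\sigma'}-\Gamma_\sigma)R_{\sigma'}(w)+\int_0^1N_1\,\partial_1F_{\sigma'}(A^\tau)\dd\tau\\
&+\int_0^1N_2\big(\partial_2F_{\sigma'}(A^\tau)-\Gamma_\sigma\,g'(A^\tau_2)\big)\dd\tau\Big].
\end{split}
\end{equation}

\emph{Estimate of one term.} For a pair $(Y,\tilde Y)$ and a number $a>0$, write $Y=\OO(a)$ if
\[
\|Y\|_{q|\sigma}+\|\tilde Y\|_{q|\sigma}\le C_qa\ \text{ a.s.\ for all }q<\infty,\qquad\big\|\,\|\delta Y\|_{q|\sigma}\big\|_m\le C_q\,a\,\Theta/\ell\ \text{ for all }q\in[1,2).
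\]
When $d<\eps$, only the first bound is meant, in each model separately. By the conditional H\"older inequality, $\OO(a)\OO(a')=\OO(aa')$. Lemmas \ref{lem:gauss} and \ref{lem:lin} and Proposition \ref{prop:apriori} give
\[
W_{\sigma,\sigma'}(z)=\OO(\ell),\qquad N_1,N_2=\OO(\ell^{4+\alpha}),\qquad R_{\sigma'}(w)=\OO(\ell^\kappa).
\]
All the arguments at which functions are evaluated below differ between the two models by at most $C\Theta$ in $L^m$. Hence \eqref{eq:fs} and \eqref{eq:Psi} give, at these arguments,
\[
f_r''=\OO(D^{\alpha-2}),\qquad g'=\OO(\ell^{\alpha-1}),\qquad\partial_1^i\partial_2^j\Psi(\cdot,\Sigma)=\OO(D^{\alpha-i}\ell^{\alpha-j}).
\]
In particular $\partial_1F_{\sigma'}(A^\tau)=\OO(D^{\alpha-2}\ell^\alpha)$. By Taylor's formula, $f_r'(A_1^\tau)-\Gamma_\sigma=\OO(\ell D^{\alpha-2})$, and the case $\tau=1$ is $\Gamma_{\sigma'}-\Gamma_\sigma$. Next,
\[
\partial_2F_{\sigma'}(a)-f_r'(a_1)g'(a_2)=\partial_1\partial_2\Psi(a,\Sigma_{\sigma'})-\partial_1\partial_2\Psi(a,\Sigma^0).
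\]
The entry $(2,2)$ of $\Sigma_{\sigma'}-\Sigma^0$ is zero. The other entries are $\Var W_{\sigma',r}(z)$ and the covariance of $W_{\sigma',r}(z)$ and $W_{\sigma',r}(w)$, which are $\OO(\ell^2)$ by Lemma \ref{lem:gauss}. By \eqref{eq:cov}, the last display at $a=A^\tau$ is therefore
\[
\OO\big(\ell^2D^{\alpha-3}\ell^{\alpha-1}+\ell^2D^{\alpha-2}\ell^{\alpha-2}\big)=\OO(D^{\alpha-2}\ell^\alpha).
\]
Thus each of the three terms in the bracket of \eqref{eq:Qinc} is $\OO(D^{\alpha-2}\ell^{1+\kappa})$. Consequently
\[
|\EE^\sigma Q_{\sigma'}-Q_\sigma|\le CD^{\alpha-2}\ell^{1+\kappa},\qquad\|\delta(\EE^\sigma Q_{\sigma'}-Q_\sigma)\|_m\le Cd^{\alpha-2}\ell^\kappa\Theta.
\]
Since $\kappa>0$ and $\ell_*\le D$, summing in \eqref{eq:tele} proves \eqref{eq:short2}.
\end{proof}

\subsection{The cancellation}

Let $\ell=(r-\sigma)^{1/4}\ge D$. We use the coordinates
\begin{equation}\label{eq:theta}
\theta_1=\frac{a_1+a_2}{2\ell},\qquad\theta_2=\frac{a_1-a_2}{D},\qquad\text{and set}\quad\hat F(\theta)=D^{1-2\alpha}F_\sigma(a).
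\end{equation}
In the next lemma and its proof, $\partial_1$ and $\partial_2$ are derivatives in $\theta$.

\begin{lemma}\label{lem:cancel}
We have $|\nabla\hat F|+|\nabla^2\hat F|\lesssim1$, $|\partial_2\delta\hat F|\lesssim\eps/d$, and
\[
|\hat F|+|\partial_1\hat F|\lesssim\frac D\ell+|\theta_2|,\qquad|\delta\hat F|+|\partial_1\delta\hat F|\lesssim\frac\eps d\Big(\frac d\ell+|\theta_2|\Big).
\]
\end{lemma}

\begin{proof}
Let $\Phi(\theta,S)=D^{-2\alpha}\Psi(a,\Sigma)$, where $S$ is the covariance $\Sigma$ expressed in the coordinates \eqref{eq:theta}. Then
\[
\hat F=\Xi(\cdot,S_\sigma),\qquad\Xi:=\frac D{2\ell}\,\partial_1\Phi+\partial_2\Phi .
\]
By Lemma \ref{lem:cov}(b), $S_\sigma$ and $\tilde S_\sigma$ belong to $\mathcal S=\{S\ge c_0\lambda^{-2}\mathrm{Id}\}$. This set is convex and invariant under $S_{12}\mapsto-S_{12}$.

Let $S_0$ correspond to $\Sigma=\frac14c_0\lambda^{-2}D^2\,\mathrm{Id}$. Since $D\le\ell$, we have $S_0\le\frac12c_0\lambda^{-2}\mathrm{Id}$. By \eqref{eq:heat},
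\[
|\Phi(\cdot,S_0)|\lesssim1,\qquad|(\Phi-\tilde\Phi)(\cdot,S_0)|\lesssim\eps/d .
\]
For $S\in\mathcal S$, $\Phi(\cdot,S)$ is obtained from $\Phi(\cdot,S_0)$ by a further Gaussian convolution, of covariance at least $\frac12c_0\lambda^{-2}\mathrm{Id}$. By this and \eqref{eq:cov}, the derivatives of $\Phi$ in $(\theta,S)$ of order at most $5$ are $\lesssim1$ on $\R^2\times\mathcal S$. Those of $\Phi-\tilde\Phi$ are $\lesssim\eps/d$.

Since $\beta\otimes\beta$ is symmetric, $\Phi$ is invariant under $(\theta_2,S_{12})\mapsto(-\theta_2,-S_{12})$. Hence $\partial_2\Phi$ and its derivatives in $(\theta_1,S_{11},S_{22})$ vanish when $\theta_2=S_{12}=0$. It follows that $\Xi$ and its derivatives of order at most $2$ in $(\theta_1,S_{11},S_{22})$ are
\[
\lesssim D/\ell+|\theta_2|+|S_{12}|.
\]
The same holds for $\Xi-\tilde\Xi$, with an extra factor $\eps/d$.

By Lemma \ref{lem:cov}(b), $|S_{12}|\le CD/\ell$ at $S_\sigma$, which proves the bounds on $\hat F$. For the differences, write
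\[
\delta\hat F=(\Xi-\tilde\Xi)(\cdot,S_\sigma)+\tilde\Xi(\cdot,S_\sigma)-\tilde\Xi(\cdot,\tilde S_\sigma).
\]
Apply the mean value theorem between $\tilde S_\sigma$ and $S_\sigma$. On this segment $|S_{12}|\le Cd/\ell$, and Lemma \ref{lem:cov}(b) gives $|\delta S_{11}|+|\delta S_{22}|\lesssim\eps/d$ and $|\delta S_{12}|\le C(\eps/d)(d/\ell)$. The bounds on $\delta\hat F$ follow.
\end{proof}

\subsection{Long lags and proof of Proposition \ref{prop:two}}

We decompose
\[
\EE^sH=\EE^s[H-K_{\sigma_*}]+\EE^s[K_{\sigma_*}-K_s]+K_s .
\]
We have $\ud\le\ell_*\le D\le L\le1$, and $\ell_*=\ud$ when $d\ge\eps$. By \eqref{eq:short2}, the first term is at most $CL^{2+\alpha}\ud^{2\alpha}$, and its difference is at most $CL^{2+\alpha}\ud^{2\alpha-1}\Theta$ in $L^m$. Both bounds are of the required form.

\paragraph{The case $r-s\le D^4$.}
Here $\sigma_*=s$ and $L\le2^{1/4}D$. The second term vanishes. By \eqref{eq:short1}, $|K_s|\le C\ud^{2\alpha}/L$ and $\|\delta K_s\|_m\le C\ud^{2\alpha-1}\rho/L$.

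\paragraph{The case $r-s>D^4$.}
Here $\ud=d$ and $L\le2^{1/4}(r-s)^{1/4}$. We first bound $K_s$. Use the coordinates \eqref{eq:theta} with $\ell=(r-s)^{1/4}$, and let $\theta$ correspond to $(\mu_s(z),\mu_s(w))$. Lemma \ref{lem:lin} gives $\|\theta_2\|_m\lesssim\Lambda D/\ell$ and $\|\delta\theta\|_m\lesssim\rho/\ell$. By Lemma \ref{lem:cancel},
\[
\|K_s\|_m\lesssim\Lambda D^{2\alpha}/L,\qquad\|\delta K_s\|_m\lesssim d^{2\alpha-1}(\Lambda\eps+\rho)/L .
\]

For the second term, we telescope along the times $s\vee(r-2^jD^4)$, $j\ge0$. Let $\sigma<\sigma'$ be two consecutive times and $\ell=(r-\sigma')^{1/4}$, so that $\sigma'-\sigma\le\ell^4$. Use the coordinates \eqref{eq:theta} at time $\sigma'$, and let $\theta$ and $\chi$ correspond to the vectors $A$ and $N$ of \eqref{eq:Kinc}. We have to bound
\[
Y=D^{2\alpha-1}\big(\hat F(\theta+\chi)-\hat F(\theta)\big).
\]
By Lemma \ref{lem:lin},
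\[
\|\chi_1\|_{2m|\sigma}\lesssim\ell^{3+\alpha},\qquad\|\chi_2\|_{2m|\sigma}\lesssim\frac D\ell\,\ell^{3+\alpha},\qquad\|\delta\chi\|_m\lesssim\ell^{2+\alpha}\Theta.
\]
Both $\theta_2$ and $\delta\theta$ are sums of an $\F_\sigma$-measurable variable and a centred Gaussian one. By Lemmas \ref{lem:lin} and \ref{lem:gauss}, the $L^m$ norms of these parts are $\lesssim\Lambda D/\ell$ for $\theta_2$, and $\lesssim\rho/\ell$ for $\delta\theta$. Let
\[
E=|\chi_1|\big(D/\ell+|\theta_2|+|\chi_2|\big)+|\chi_2|.
\]
By \eqref{eq:prod}, $\|E\|_m\lesssim\Lambda D\ell^{2+\alpha}$ and $\|\,|\delta\theta|\,|\chi|\,\|_m\lesssim\rho\,\ell^{2+\alpha}$. Lemma \ref{lem:cancel} and \eqref{eq:four} give
\[
|Y|\lesssim D^{2\alpha-1}E,\qquad|\delta Y|\lesssim d^{2\alpha-1}\Big(\frac\eps dE+|\delta\chi|+|\delta\theta|\,|\chi|\Big).
\]
Hence $\|Y\|_m\lesssim\Lambda D^{2\alpha}\ell^{2+\alpha}$ and $\|\delta Y\|_m\lesssim d^{2\alpha-1}\ell^{2+\alpha}\Theta$. Summing over the dyadic scales $\ell\le L$, we obtain
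\[
\|\EE^s[K_{\sigma_*}-K_s]\|_m\lesssim\Lambda D^{2\alpha}L^{2+\alpha},\qquad\|\delta\EE^s[K_{\sigma_*}-K_s]\|_m\lesssim d^{2\alpha-1}L^{2+\alpha}\Theta.
\]
Since $D^{2\alpha}\le d^{2\alpha}$, this completes the proof of Proposition \ref{prop:two}. \qed

\appendix
\section{General lemmas and estimates}\label{app}

\subsection{Kernel estimates}

The kernels $p(z,w)$ make sense for negative times too. We use the notation \eqref{eq:dD}.

\begin{lemma}\label{lem:ker}
In any model, for $0<t-r\le2$ and every $J$,
\begin{align}
0\le p(z,w)&\le C_JD^{-2}\lambda^{-J},\label{eq:p1}\\
|p(z,w)-p_{t-r}(x-y)|&\le C_J(\nu/d)^2\,d^{-2}\lambda^{-J}\qquad\text{if }d\ge\nu.\label{eq:p2}
\end{align}
If $0\le r'<r\le t$ and $\ell=(r-r')^{1/4}\ge D$, then
\begin{equation}\label{eq:pinc}
\big|p(z,(r',\cdot))-p(w,(r',\cdot))\big|_\ell\le C\,(D^2+|x-y|)/\ell^2 .
\end{equation}
For two models,
\begin{equation}\label{eq:pnorm}
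|p(z,(r,\cdot))|_d+\int_\T p(z,w)\dd x\le C,\qquad|\delta p(z,(r,\cdot))|_d+\int_\T|\delta p(z,w)|\dd x\le C\min\Big(1,\frac{\eps^2}{d^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For the continuous kernel, these are the usual Gaussian bounds. Consider the discrete kernel. If $d<\nu$, it involves a bounded number of steps, so it is at most $2n$ and vanishes for $|x-y|>C/n$. This gives \eqref{eq:p1} in this case.

If $d\ge\nu$, then $t-r>8h$. Let $\pi_j$ be the law at time $j$ of the walk on $\mathbb Z$ with steps $-1,0,1$ of probabilities $c,1-2c,c$. Its steps are bounded and have span $1$. The non-uniform local limit theorem \cite[Chapter VII, Theorem 16]{Pe} gives
\[
\big|\pi_j(i)-(4\pi cj)^{-1/2}e^{-i^2/(4cj)}\big|\le C_J\,j^{-1}\big(1+|i|/\sqrt j\big)^{-J},\qquad j\ge1,\ i\in\mathbb Z.
\]
Multiply by $2n$ and periodise. This proves \eqref{eq:p2} with $p_{jh}(x_n-y_n)$ in place of $p_{t-r}(x-y)$, where $|jh-(t-r)|\le2h$. Moving the arguments of the heat kernel by $2h$ in time and $1/n$ in space produces an error of the same order. Hence \eqref{eq:p2} holds, and \eqref{eq:p1} follows. Finally, \eqref{eq:pinc} follows from the continuous case and \eqref{eq:p2}, and \eqref{eq:pnorm} follows from \eqref{eq:p1} and \eqref{eq:p2}.
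\end{proof}

\subsection{The Gaussian part and the initial condition}

\begin{lemma}\label{lem:gauss}
Let $s\le s'\le t$ and $\ell=(t-s)^{1/4}>0$. Then
\[
\|W_{s,s'}(z)\|_2\le C(s'-s)^{1/4},\qquad\|\delta W_{s,s'}(z)\|_2\le C\eps,\qquad|\delta\sqrt{v_s(z)}|\le C\eps,
\]
and $c_0(\ell\vee\nu)\le\sqrt{v_s(z)}\le C(\ell\vee\nu)$. Moreover, for $j\ge0$,
\begin{equation}\label{eq:fs}
\|f_s^{(j)}\|_\infty\le C_j(\ell\vee\nu)^{\alpha-j},\qquad\|\delta f_s^{(j)}\|_\infty\le C_j\,\eps\,\ell^{\alpha-j-1}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $W$ and $\delta W$ follow from \eqref{eq:pnorm}, since $\int_0^\infty\min(1,\eps^4/\tau)\,\tau^{-1/2}\dd\tau=4\eps^2$. They imply the bound on $\delta\sqrt{v_s}$ and the upper bound on $v_s$. In a continuous model, $\sqrt{v_s}\ge c_0\ell$. Comparing a discrete model with a continuous one gives $\sqrt{v_s}\ge\max(\nu,c_0\ell-C\nu)$, hence the lower bound. Finally, \eqref{eq:fs} follows from \eqref{eq:heat} and the identity $\partial_aG_{a^2}\beta=a\,(G_{a^2}\beta)''$.
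\end{proof}

\begin{lemma}\label{lem:init}
We have $\|\delta I(z)\|_m\le C\rho$. If $r^{1/4}\ge\ell\ge D$, then $\|I_-\|_m\le C\Lambda\lambda D^2/\ell$. If moreover $d\ge\eps$, then $\|\delta I_-\|_m\le C\lambda\rho\,d/\ell$.
\end{lemma}

\begin{proof}
Let $\psi_*=\psi$ in a continuous model and $\psi_*(y)=\psi(y_n)$ in a discrete one. Then $[\psi_*-\psi]_0\le\Lambda\nu$ and $[\delta\psi_*]_0\le C\rho$. For $t>0$, we have $I(z)=\int p(z,(0-,y))\,\psi_*(y)\dd y$, and this kernel has mass one. Therefore
\[
I(z)-P_t\psi_*(x)=\int\big(p(z,(0-,y))-p_t(x-y)\big)\big(\psi_*(y)-\psi(x)\big)\dd y .
\]
By \eqref{eq:p1} and \eqref{eq:p2}, this is at most $C\Lambda\nu^2/(t^{1/4}\vee\nu)$ in $L^m$. The bound on $\delta I$ follows; at $t=0$ it holds because $I=\psi_*$.

For the increments, write $P\psi_*=P\psi+P(\psi_*-\psi)$. For $P\psi$, use $\|\partial_xP_t\psi(x)\|_m\le C\Lambda t^{-1/4}$ and $\|\partial_tP_t\psi(x)\|_m\le C\Lambda t^{-3/4}$. By \eqref{eq:pinc}, the increments of $P(\psi_*-\psi)$ and of $P\,\delta\psi_*$ are at most $C\lambda(D/\ell)^2$ times $\Lambda\nu$ and $\rho$ respectively. Collecting the terms gives the last two bounds.
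\end{proof}

\begin{lemma}\label{lem:cov}
Let $\sigma<r<t$ and $\ell=(r-\sigma)^{1/4}$. Let $\zeta_1,\zeta_2$ be independent standard Gaussian variables, independent of $\xi$, and set
\[
Z_1=W_{\sigma,t}(z)+\nu\zeta_1,\qquad Z_2=W_{\sigma,r}(w)+\nu\zeta_2 .
\]
\begin{enumerate}[label=(\alph*)]
\item If $\ell\le D$, the covariance $S$ of $(Z_1/D,Z_2/\ell)$ satisfies $S\ge c_0\mathrm{Id}$. If also $d,\ell\ge\eps$, then $|\delta S|\le C\eps/\ell$.
\item If $\ell\ge D$, the covariance $S$ of $\big(\frac{Z_1+Z_2}{2\ell},\frac{Z_1-Z_2}D\big)$ satisfies $S\ge c_0\lambda^{-2}\mathrm{Id}$ and $|S_{12}|\le CD/\ell$. If also $d\ge\eps$, then $|\delta S_{11}|+|\delta S_{22}|\le C\lambda\eps/d$ and $|\delta S_{12}|\le C\eps/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part $W_{r,t}(z)+\nu\zeta_1$ of $Z_1$ is independent of the rest of $Z_1$ and of $Z_2$. By Lemma \ref{lem:gauss}, for all $a,a'\in\R$,
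\begin{equation}\label{eq:lnd}
\|aZ_1+a'Z_2\|_2\ge c_0|a|D,\qquad\|Z_2\|_2\ge c_0\ell,\qquad\|\delta Z_1\|_2+\|\delta Z_2\|_2\le C\eps .
\end{equation}

(a) Here $\|Z_1\|_2\le CD$, so $\|aZ_1+a'Z_2\|_2\ge c_0|a'|\ell-C|a|D$. Combined with \eqref{eq:lnd}, this gives $S\ge c_0\mathrm{Id}$. The bound on $\delta S$ follows from \eqref{eq:lnd} and the Cauchy--Schwarz inequality.

(b) Here $\|Z_1\|_2+\|Z_2\|_2\le C\ell$. Also $\|Z_1-Z_2\|_2\le C\lambda D$, by Lemma \ref{lem:gauss} for the times after $r-D^4$ and by \eqref{eq:pinc} for the earlier times. Hence $\|aZ_1+a'Z_2\|_2\ge c_0|a+a'|\ell-C\lambda|a|D$. Combining this with \eqref{eq:lnd}, we get
\[
\|aZ_1+a'Z_2\|_2\ge c_0\lambda^{-1}\big(|a+a'|\ell+|a|D\big),
\]
which implies $S\ge c_0\lambda^{-2}\mathrm{Id}$. The bounds on $\delta S_{11}$ and $\delta S_{22}$ follow as in (a).

Finally, $2\ell D\,S_{12}=\Var Z_1-\Var Z_2$. In a continuous model, this equals $\int_{r-\sigma}^{t-\sigma}\mathsf q(\tau)\dd\tau\le Cd^2$, where $\mathsf q(\tau)=\|p_\tau\|_{L^2}^2$. In a discrete model, it equals $\int_{r_h-\sigma}^{t_h-\sigma}\mathsf q_n(\tau)\dd\tau$, where $\mathsf q_n(\tau)=2n\sum_{y\in\T_n}\Pi^{\lfloor\tau/h\rfloor}(0,y)^2$. We have $\mathsf q_n\le2n$, and $|\mathsf q_n(\tau)-\mathsf q(\tau)|\le C\nu^2/\tau$ for $\tau\ge\nu^4$ by \eqref{eq:p1} and \eqref{eq:p2}. So the two integrals differ by at most $Cnh+C\nu^2d^4/\ell^4\le C\nu^2$. This proves the bounds on $S_{12}$ and $\delta S_{12}$.
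\end{proof}

\end{document}
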